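# Quasi-resonant normal form and almost global stability for Hamiltonian PDEs on arbitrary surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the nonlinear Schrödinger equation near a ground state, and the nonlinear plate equation near rest, on an arbitrary compact surface with or without boundary. For almost every value of the mass parameter and every $r$, a perturbation of size $\varepsilon$ in a sufficiently high Sobolev norm remains $O(\varepsilon)$ in the same norm up to time $\varepsilon^{-r}$.

Stability of this kind was known only in special geometries, where the spectrum splits into separated clusters. On a general surface the differences of eigenvalues may be dense, and the small divisors lose derivatives.

We replace the clusters by dyadic blocks whose endpoints are energies around which the spectrum is sparse at all scales. A quasi-resonant normal form removes the few interactions that cross these endpoints and keeps those inside the blocks. The only spectral input is a linear bound on the counting function. An example shows that no higher power can be allowed in the underlying abstract theorem.

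**Keywords:** Hamiltonian PDEs, long-time stability, quasi-resonant normal forms, small divisors, boundary value problems.

## 1. Introduction

Waves on a compact manifold cannot escape to infinity, and resonances decide whether a small solution stays small. An equilibrium is called *almost globally stable* if, for every $r$, perturbations of size $\varepsilon$ in a high enough Sobolev space remain $O(\varepsilon)$ in that space for $|t|\le\varepsilon^{-r}$. In dimension at least two, this property has been established only when the spectrum is known almost explicitly. We prove it on every surface, for equations with dispersion of order two.

Let $M$ be a smooth compact connected Riemannian surface with smooth, possibly empty, boundary. Integrals are taken with respect to the normalized volume. The first equation is
$$
i\partial_tz=-\Delta z+f(|z|^2)z,\qquad \partial_nz|_{\partial M}=0,\qquad f\in C^\infty(\mathbb R;\mathbb R).\tag{1.1}
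$$
Its ground state of mass $\rho>0$ is $\sqrt\rho\,e^{-if(\rho)t}$. It is linearly stable when $m:=\rho f'(\rho)>-\lambda_1/2$, where $\lambda_1$ is the first nonzero eigenvalue of $-\Delta$. We set
$$
d_s(z):=\inf_{\theta\in\mathbb R}\|z-\sqrt\rho\,e^{i\theta}\|_{H^s}.
$$
A datum is *compatible of order $k$* if its time derivatives of orders $0,\dots,k$, computed from the equation, satisfy the boundary condition. This is the usual necessary condition for regularity. It is void if $\partial M=\emptyset$, and it holds for data which are constant near $\partial M$.

**Theorem 1.1.** *There is a set $\mathscr N\subset\mathbb R$ of measure zero, depending only on $M$, with the following property. Assume $\rho f'(\rho)\in(-\lambda_1/2,\infty)\setminus\mathscr N$. Given $r\in\mathbb N$ and an integer $k\ge k_0(r)$, there are $\varepsilon_0,C>0$ such that every $z_0\in H^{2k+2}(M)$, compatible of order $k$, with*
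$$
\|z_0\|_{L^2}^2=\rho,\qquad \varepsilon:=d_{2k+2}(z_0)\le\varepsilon_0,
$$
*generates a unique solution $z\in C^0([-\varepsilon^{-r},\varepsilon^{-r}];H^{2k+2})$ of (1.1), and*
$$
\sup_{|t|\le\varepsilon^{-r}}d_{2k+2}(z(t))\le C\varepsilon .
$$
*If $\partial M=\emptyset$, the exponent $2k+2$ can be any real number $\ge 2k_0(r)+2$.*

The second equation describes a clamped plate:
$$
\partial_t^2\psi+\Delta^2\psi+m\psi=f(x,\psi),\qquad \psi|_{\partial M}=\partial_n\psi|_{\partial M}=0,\tag{1.2}
$$
where $f\in C^\infty(M\times\mathbb R;\mathbb R)$ and $f=O(\psi^2)$.

**Theorem 1.2.** *For almost every $m>0$, every $r\in\mathbb N$ and every integer $k\ge k_0(r)$, there are $\varepsilon_0,C>0$ with the following property. If the datum is compatible of order $k$ and has norm $\varepsilon\le\varepsilon_0$ in $H^{2k+2}\times H^{2k}$, then the solution of (1.2) exists for $|t|\le\varepsilon^{-r}$, and on this interval*
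$$
\|\psi(t)\|_{H^{2k+2}}+\|\partial_t\psi(t)\|_{H^{2k}}\le C\varepsilon .
$$

Nothing is assumed on the geodesic flow, the multiplicities or the eigenfunctions. Both results follow from the abstract Theorem 2.3, which applies when the number of frequencies below $E$ is $O(E)$.

Proposition 2.4 shows that the abstract theorem is false under the bound $O(E^{1+\delta})$, for any $\delta>0$. That example is a system of oscillators, not a PDE on a manifold. We do not decide the stability question for (1.1) in dimension three or for the Klein–Gordon equation on surfaces.

**Stability in special geometries.** After the work of Bourgain [11], almost global stability was proved in one dimension by Bambusi [1] and Bambusi–Grébert [6], and on Zoll manifolds in [3]. Faou, Gauckler and Lubich [16] treated plane waves of the Schrödinger equation on the square torus. Arbitrary flat tori were reached in [5], and manifolds with globally integrable geodesic flow in [4]. The last two works rest on cluster decompositions of the type introduced by Bourgain [12]. For the wave equation on tori see also [17].

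**General manifolds.** Delort and Szeftel [15] proved non-resonance conditions that lose a power of the largest frequency. Such conditions have given stability times exceeding the local one by a fixed power; see Delort–Imekraz [14].

The closest result to ours is due to Bambusi, Bernier, Grébert and Imekraz [2]. Extending [8], they prove almost global *existence* on every closed manifold, in particular for (1.1) near ground states. They control a norm much weaker than that of the datum. For the top norm they have only an exponential bound in time, and they point out that its boundedness is unknown. Theorem 1.1 gives stability in the top norm in dimension two.

**Boundaries.** The nonlinearity does not in general preserve the domains of high powers of the linear operator. This is why high-regularity results on an interval, such as [1, 6], impose a parity condition. Bernier and Grébert [9] avoid it by working in the energy space and controlling low modes. Our proof needs no such condition.

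**Notations.** We write $A\lesssim B$ for $A\le CB$, and $A\sim B$ when both inequalities hold. Constants may depend on the equation, on $m$, on degrees and on regularity indices. They never depend on $\varepsilon$, on time, or on the parameter $N$ introduced below.

### 1.1. Main ideas and plan of the proof

The strategy comes from the work of Feola, Montalto and Murgante [18] on three-dimensional water waves. They split the frequencies at a threshold depending on $\varepsilon$. Below it, they remove only selected interactions and retain a quasi-resonant part that preserves the dyadic blocks of [7]. This part does not affect an energy whose weight is constant on each block. Above the threshold, the energy estimate gains the inverse of the threshold.

Those blocks come from the geometry of $\mathbb Z^2$, so on a general surface a substitute is needed. The dangerous monomials are
$$
u_{j_1}\bar u_{j_2}\times(\text{modes of frequency}\le N),\qquad \omega_{j_1},\omega_{j_2}\gg N,
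$$
where $N$ is a small negative power of $\varepsilon$. Their divisors cannot all be bounded below by a power of $N$. However, the block energy requires us to remove only those for which $j_1$ and $j_2$ lie in different blocks. If the divisor is small, both frequencies are then within $O(N)$ of an endpoint.

On a surface the mean density of eigenvalues is bounded. Hence each dyadic interval contains an energy having only $O(\ell)$ eigenvalues within distance $\ell$, for all $\ell$. We use these energies as endpoints, and place the threshold at the $N$-th of them, near $2^N$. Only $N^{O(1)}$ small divisors then have to be inverted, and a single parameter suffices to control them. This is done in Sections 3 and 4.

The normal form is constructed in one fixed space of low regularity. It also removes every monomial whose divisor is at least $2$ in modulus. What is left obeys an approximate convolution rule, which replaces estimates on products of eigenfunctions. High regularity is measured by time derivatives, which respect the boundary conditions. It is converted into decay of the coefficients only in Section 5, after the normal form.

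Two further ingredients are borrowed. Monomials with three high modes are negligible, as in [1, 6]. Monomials with two high modes have a negligible effect on the low ones, as in [8].

## 2. Functional Setting

### 2.1. The abstract equation

Let $0\le\lambda_1\le\lambda_2\le\cdots$ satisfy
$$
\#\{j:\lambda_j\le E\}\le C_WE\qquad(E\ge1),\tag{2.1}
$$
and put $\langle j\rangle:=1+\lfloor\lambda_j\rfloor$. We consider two families of frequencies:

- **(S)** $\omega_j=\sqrt{\lambda_j^2+2m\lambda_j}$, where $\lambda_1>0$ and $m>-\lambda_1/2$;
- **(P)** $\omega_j=\sqrt{\lambda_j^2+m}$, where $m>0$.

With $c_m=m$ and $c_m=0$ respectively, we have, locally uniformly in $m$,
$$
\omega_j\sim\langle j\rangle,\qquad \omega_j=\lambda_j+c_m+O(\langle j\rangle^{-1}).\tag{2.2}
$$
Let $\Omega=\operatorname{diag}(\omega_j)$, and let $h^s$ be the space of complex sequences with norm $\|u\|_s=\|\Omega^su\|_{\ell^2}$. Smoothness is meant in the real sense.

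Fix $\nu\in[\frac12,2]$. We equip $h^\nu$ with the symplectic form $\varpi(u,v)=2\operatorname{Re}\sum iu_j\bar v_j$. The vector field $X_F=-i\partial_{\bar u}F$ is characterized by $dF[v]=\varpi(X_F,v)$, and $\{F,G\}:=dF[X_G]$. We assume:

**(H)** $P$ is real and smooth near $0\in h^\nu$, $P=O(u^3)$, and $X_P$ is smooth with values in $h^\nu$.

The Hamiltonian $H=H_2+P$, with $H_2=\sum\omega_j|u_j|^2$, is smooth near $0\in h^\nu$ and generates
$$
\dot u=-i\Omega u+X_P(u).\tag{2.3}
$$
This equation has unique local mild solutions in $h^\nu$. They continue as long as $\|u\|_\nu$ stays small.

**Definition 2.1 (Compatible data).** We call $u^0\in h^\nu$ compatible of order $k$ if the recursion
$$
u^{l+1}=-i\Omega u^l+\partial_t^l\Big|_{t=0}X_P\Big(\sum_{n\le l}\frac{t^n}{n!}u^n\Big),\qquad 0\le l<k,
$$
stays in $h^\nu$. We then set $[u^0]_k:=\sum_{l\le k}\|u^l\|_\nu$.

**Lemma 2.2.** *A mild solution $u\in C^0(I;h^\nu)$ whose datum is compatible of order $k$ belongs to $C^k(I;h^\nu)$.*

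*Proof.* We prove this for any smooth semilinear perturbation of a unitary group on a Hilbert space. A mild solution with datum in the domain of the generator is $C^1$ [20, Theorem 6.1.5]. This is the case $k=1$. Differentiating Duhamel's formula shows that $(u,\dot u)$ is a mild solution of a system of the same type. Its datum is compatible of order $k-1$, so induction applies. ∎

**Theorem 2.3.** *Assume (2.1), with frequencies (S) or (P). For $m$ outside a null set depending only on the frequency family, the following holds for every $P$ satisfying (H). Given $r\in\mathbb N$ and an integer $k\ge k_0(r)$, there are $\varepsilon_0,C>0$ such that, if $u^0$ is compatible of order $k$ and $\varepsilon:=[u^0]_k\le\varepsilon_0$, the solution of (2.3) exists and satisfies*
$$
[u(t)]_k\le C\varepsilon\qquad\text{for }|t|\le\varepsilon^{-r}.
$$

**Proposition 2.4 (Optimality of the exponent in (2.1)).** *Let $0<\delta\le1$. There are a sequence with $\#\{j:\lambda_j\le E\}\lesssim E^{1+\delta}$ and a polynomial $P=O(u^3)$, with $X_P$ continuous on every $h^s$, $s\geq0$, having the following property. For frequencies (P), every $m\in[1,4]$, $s\ge2$ and $K>1$, there are solutions with $\varepsilon=\|u(0)\|_s$ arbitrarily small and*
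$$
\|u(T)\|_s\ge K\varepsilon\quad\text{for some }0<T\le\varepsilon^{-2-2/\delta}.
$$

For such a $P$, the recursion in Definition 2.1 gives $[u]_k\sim\|u\|_{\nu+k}$ when either side is small. Thus the conclusion of Theorem 2.3 fails. The proof is in Appendix A.

Once $k$ is fixed, we use for curves the time-dependent quantities
$$
|u|_l:=\sum_{n=0}^{k-l}\|\partial_t^nu(t)\|_{\nu+l},\qquad 0\le l\le k.\tag{2.4}
$$
Along a solution, $|u|_0=[u(t)]_k$.

### 2.2. Polynomials

For $q\ge3$, let $\mathcal P_q$ consist of the real homogeneous polynomials $Q$ of degree $q$ on $h^\nu$ such that
$$
\|Q\|:=\sup_{\|u\|_\nu\le1}\|X_Q(u)\|_\nu<\infty .
$$
Write $Q(u)=\widetilde Q(U,\dots,U)$, where $U=(u^+,u^-)=(u,\bar u)$ and $\widetilde Q$ is symmetric and complex $q$-linear. By polarization and duality,
$$
|\widetilde Q(U_1,\dots,U_q)|\lesssim\|Q\|\,\|U_1\|_{-\nu}\prod_{i\ge2}\|U_i\|_\nu .\tag{2.5}
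$$
A *multi-index* is a pair $(\mathbf j,\boldsymbol\sigma)\in\mathbb N^q\times\{\pm1\}^q$. The values $Q_{\mathbf j}^{\boldsymbol\sigma}$ of $\widetilde Q$ on basis vectors determine $Q$. The associated monomial and divisor are
$$
u_{\mathbf j}^{\boldsymbol\sigma}=\prod_iu_{j_i}^{\sigma_i},\qquad D=\sum_i\sigma_i\omega_{j_i},\qquad\text{so that}\quad\{H_2,u_{\mathbf j}^{\boldsymbol\sigma}\}=iD\,u_{\mathbf j}^{\boldsymbol\sigma}.
$$
In conditions on multi-indices we always order the entries so that $\lambda_{j_1}\ge\dots\ge\lambda_{j_q}$. By (2.2),
$$
|D|<2\quad\Longrightarrow\quad\Big|\sum_i\sigma_i\langle j_i\rangle\Big|\lesssim1,\qquad\langle j_1\rangle\lesssim\langle j_2\rangle .\tag{2.6}
$$
There is also a constant $C_2$, locally uniform in $m$, such that
$$
|D|<2,\ \ \langle j_1\rangle\ge C_2\langle j_3\rangle\quad\Longrightarrow\quad\sigma_1=-\sigma_2,\ \ \lambda_{j_1}-\lambda_{j_2}\le C_2\langle j_3\rangle .\tag{2.7}
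$$

### 2.3. Admissible maps

**Definition 2.5.** Let $G=(G_N)$ be a family of smooth maps from neighbourhoods of $0\in h^\nu$ to $h^\nu$, with $G_N(0)=0$. It is *admissible with exponent $\kappa\ge1$* if, for each $l$, the maps $u\mapsto N^\kappa G_N(N^{-\kappa}u)$ are defined on the unit ball and bounded there in $C^l$, uniformly for $N\ge N(l)$.

The exponent can always be increased. The following facts are consequences of scaling and the chain rule.

- A fixed smooth map vanishing at $0$ is admissible. So is a homogeneous polynomial map of degree at least two and norm $O(N^c)$.
- The Taylor term of degree $n$ of an admissible map has norm $O(N^{\kappa(n-1)})$.
- If $G$ and $G'$ are admissible, so are $G+G'$, $G\circ G'$ and $dG[G']$.
- If $G$ is admissible and $G=O(u^2)$, its flow is admissible uniformly for $|t|\le1$. Indeed, with exponent $\kappa+1$ the rescaled field is $O(1/N)$ in every $C^l$ on the ball of radius $2$.

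In each case the new exponent depends only on the old ones and on $c$.

If $G$ is admissible and $G=O(u^n)$, the formulas of Taylor and Faà di Bruno, applied to the rescaled map, give for every $C^k$ curve
$$
|G(u)|_0\lesssim(N^\kappa|u|_0)^{n-1}|u|_0\qquad\text{whenever }N^\kappa|u|_0<1.\tag{2.8}
$$
It will be essential that $\kappa$ does not depend on $k$.

## 3. Spectral Cuts and Non-Resonance Conditions

We first choose the endpoints of the blocks. The argument is the one behind the Hardy–Littlewood maximal inequality.

**Lemma 3.1 (Cuts).** *Let $C_1=30C_W$. There are $E_\alpha\in(2^\alpha,2^{\alpha+1})$, $\alpha\ge1$, such that*
$$
\#\{j:|\lambda_j-E_\alpha|<\ell\}\le C_1\ell\qquad\text{for all }\ell>0.\tag{3.1}
$$
*In particular $|\lambda_j-E_\alpha|\ge1/(2C_1)$ for all $j$.*

*Proof.* For $\ell\ge2^\alpha$, the bound holds at every point of $(2^\alpha,2^{\alpha+1})$ by (2.1). Suppose that each point is the centre of an interval of radius $\ell<2^\alpha$ violating it. Vitali's lemma gives disjoint such intervals whose radii satisfy $\sum10\ell\ge2^\alpha$. They contain more than $3C_W2^\alpha$ of the $\lambda_j$, all below $3\cdot2^\alpha$. This contradicts (2.1). ∎

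Set $E_0=-1$ and define the *blocks*
$$
B_\alpha=\{j:E_{\alpha-1}<\lambda_j<E_\alpha\}.
$$
They do not depend on $m$, and $\langle j\rangle\sim E_\alpha$ on $B_\alpha$. A multi-index is *balanced* if $\sum_{i:\,j_i\in B_\alpha}\sigma_i=0$ for every $\alpha$.

**Proposition 3.2 (Non-resonance).** *For almost every $m$ and every $q\ge3$ there is $\gamma>0$ such that, with $\tau$ depending only on $q$:*

*(a) an unbalanced multi-index satisfies $|D|\ge\gamma\langle j_1\rangle^{-\tau}$;*

*(b) if $\lambda_{j_2}<E_\alpha<\lambda_{j_1}$, then $|D|\ge\gamma(\alpha\langle j_3\rangle)^{-\tau}$.*

Part (a) is of the type proved in [15, 2]. The new statement is (b), where the high frequencies enter only through $\alpha\sim\log E_\alpha$.

*Proof.* It suffices to let $m$ vary in a compact interval of allowed values.

**Step 1: an interpolation inequality.** Put $x_j=(m+\lambda_j/2)^{-1}$ in case (S), and $x_j=(m+\lambda_j^2)^{-1}$ in case (P). Then
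$$
\partial_m^l\omega_j=e_l\,\omega_jx_j^l\quad(e_l\ne0),\qquad\omega_jx_j=\Gamma(x_j),
$$
where $\Gamma(x)=2\sqrt{1-mx}$ and $\Gamma(x)=\sqrt x$ respectively. If $\langle j\rangle\le L$, then $x_j$ lies in the bounded interval $J=[cL^{-2},x_1]$. In case (S), $1-mx$ is bounded away from zero on $J$.

Consider a sum $S=\sum\sigma_i\omega_{j_i}$ of at most $q$ terms, all with $\langle j_i\rangle\le L$. For $g\in C^{q-1}(J)$ we claim that
$$
\Big|\sum_i\sigma_i\Gamma(x_{j_i})g(x_{j_i})\Big|\lesssim\|g\|_{C^{q-1}(J)}\max_{1\le l\le q}|\partial_m^lS| .\tag{3.2}
$$
Replace $g$ by its interpolation polynomial at the distinct nodes $x_{j_i}$, which has degree less than $q$. Divided differences are bounded by derivatives. Newton's formula therefore shows that the coefficients of this polynomial are $O(\|g\|_{C^{q-1}})$, however close the nodes are. The power $x^{l-1}$ contributes $e_l^{-1}\partial_m^lS$. This proves (3.2).

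**Step 2: two families of functions.** The first family consists of the divisors $F=D$ of unbalanced multi-indices, with $L=\langle j_1\rangle$. For some cut, the signs of the indices below it have nonzero sum.

Choose $\eta$ equal to $1$ at the corresponding nodes and to $0$ at the others. By Lemma 3.1, the two groups of nodes are at distance $\gtrsim L^{-4}$. We may therefore arrange that $\|\eta/\Gamma\|_{C^{q-1}(J)}\lesssim L^{6q}$. Applying (3.2) with $g=\eta/\Gamma$ gives
$$
\max_{0\le l\le q}|\partial_m^lF|\gtrsim L^{-6q},\qquad\|F\|_{C^{q+1}}\lesssim L.\tag{3.3}
$$

The second family consists of the functions
$$
F=\sigma_1(\lambda_{j_1}-\lambda_{j_2})+S,\qquad S=\sum_{i\ge3}\sigma_i\omega_{j_i},\qquad L=\langle j_3\rangle,
$$
with $\lambda_{j_2}<E_\alpha<\lambda_{j_1}$ and $\lambda_{j_1}-\lambda_{j_2}\le C_2L$. Taking $g=1/x$ in (3.2) gives
$$
C_1^{-1}\le\lambda_{j_1}-\lambda_{j_2}\le|F|+|S|\lesssim L^{2q}\max_{0\le l\le q}|\partial_m^lF| .
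$$
So (3.3) holds for this family too.

**Step 3: measure estimates.** We use the classical sublevel bound: if $|F^{(l)}|\ge\beta$ on an interval and $l\geq1$, then $\{|F|<\zeta\}$ has measure at most $C_l(\zeta/\beta)^{1/l}$ there (see [13]).

By (3.3), the parameter interval splits into $O(L^{6q+1})$ pieces, on each of which one fixed derivative of order at most $q$ has modulus $\gtrsim L^{-6q}$. Hence
$$
\operatorname{meas}\{m:|F|<\zeta\}\lesssim L^{6q+7}\zeta^{1/q}.
$$
For given $L$, the first family has $O(L^q)$ members. For given $(\alpha,L)$, so does the second, because (3.1) leaves only $O(L)$ choices for each of $j_1$ and $j_2$.

Take $\zeta=\gamma_1(\alpha L)^{-\tau_1}$ with $\tau_1=q(7q+9)$, where $\alpha=1$ for the first family. The total excluded measure is $O(\gamma_1^{1/q})$. Thus, for almost every $m$, some $\gamma_1>0$ satisfies
$$
|F|\ge\gamma_1(\alpha L)^{-\tau_1}\tag{3.4}
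$$
in both families. This proves (a).

**Step 4: proof of (b).** The index $j_1$ is alone in its block, so the multi-index is unbalanced. Let $L=\langle j_3\rangle$ and let $K$ be a large constant.

If $\langle j_1\rangle\le K(\alpha L)^{\tau_1}$, then (a) gives (b) with $\tau=\tau_1^2$. Otherwise we may assume $|D|<2$, and (2.7) applies. The corresponding function $F$ belongs to the second family, and (2.2), (2.6) give $|D-F|\lesssim\langle j_1\rangle^{-1}$. For $K$ large, this is at most half the lower bound (3.4). ∎

From now on $m$ is fixed as in Proposition 3.2.

## 4. Quasi-Resonant Normal Form

Let $N$ be a large integer. The frequency threshold is $E_N\sim2^N$.

**Definition 4.1 (Normal form).** A multi-index is *selected* if $|D|<2$, $\lambda_{j_3}\le N$, and one of the following holds:

1. $\lambda_{j_1}\le N^2$ and the multi-index is unbalanced;
2. $\lambda_{j_1}>N^2$ and $\lambda_{j_2}<E_\alpha<\lambda_{j_1}$ for some $\alpha\le N$.

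A polynomial $Z\in\mathcal P_q$ is *in normal form* if $Z_{\mathbf j}^{\boldsymbol\sigma}=0$ whenever $|D|\ge2$ or $(\mathbf j,\boldsymbol\sigma)$ is selected.

**Proposition 4.2.** *Let $p\ge3$. There is $\kappa\geq1$, depending only on $p$, such that for large $N$ there is a symplectic local diffeomorphism $\mathcal T$ of $h^\nu$ with*
$$
H\circ\mathcal T=H_2+Z+\mathcal R,\qquad Z=\sum_{q=3}^pZ_q,
$$
*on the ball of radius $N^{-\kappa}$. Moreover:*

- *$Z_q\in\mathcal P_q$ is in normal form and $\|Z_q\|\lesssim N^{\kappa(q-2)}$;*
- *$\mathcal T^{\pm1}-\mathrm{Id}=O(u^2)$ and $X_{\mathcal R}=O(u^p)$, and these maps are admissible with exponent $\kappa$.*

### 4.1. The homological equation

**Lemma 4.3.** *For $Q\in\mathcal P_q$ there are $\chi,Z_q\in\mathcal P_q$, with $Z_q$ in normal form, such that*
$$
\{H_2,\chi\}+Q=Z_q,\qquad\|\chi\|+\|Z_q\|\lesssim N^{3q+2\tau}\|Q\| .
$$

*Proof.* **Large divisors.** These are removed by averaging against an integrable kernel, as for the operator equations in [10]. Take a real even function $\vartheta\in C_c^\infty((-2,2))$ equal to $1$ on $[-1,1]$. Both $\vartheta(D)$ and $i(1-\vartheta(D))/D$ belong to $H^1(\mathbb R)$, and changing the sign of $D$ conjugates them. Thus
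$$
\vartheta(D)=\int a(t)e^{-itD}dt,\qquad i\,\frac{1-\vartheta(D)}D=\int b(t)e^{-itD}dt
$$
with real $a,b\in L^1(\mathbb R)$. Define
$$
Q'(u)=\int a(t)\,Q(e^{-it\Omega}u)\,dt,\qquad\chi'(u)=\int b(t)\,Q(e^{-it\Omega}u)\,dt .
$$
The linear flow is symplectic and isometric, so $\|Q'\|+\|\chi'\|\lesssim\|Q\|$. Comparing coefficients gives $\{H_2,\chi'\}+Q=Q'$. The coefficients of $Q'$ are $\vartheta(D)Q_{\mathbf j}^{\boldsymbol\sigma}$.

**Selected multi-indices.** By (2.1), there are $O(N^{q+2})$ of the first kind. For the second kind, (2.7) places $\lambda_{j_1}$ and $\lambda_{j_2}$ within $O(N)$ of $E_\alpha$. By (3.1), there are $O(N\cdot N^2\cdot N^{q-2})$ of them. In both cases Proposition 3.2 gives $|D|\gtrsim N^{-2\tau}$.

For a selected multi-index, (2.5) bounds the coefficient of $Q'$ by $CN^{2(q-2)}\|Q\|$. By (2.6), the vector field of the monomial has norm $O(1)$ on $h^\nu$.

Let $Q''$ be the sum of the selected terms of $Q'$. Let $\chi''$ be the same sum with each coefficient multiplied by $i/D$. Both are real, since selection is invariant under $\boldsymbol\sigma\mapsto-\boldsymbol\sigma$. The triangle inequality gives
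$$
\|Q''\|\lesssim N^{3q}\|Q\|,\qquad\|\chi''\|\lesssim N^{3q+2\tau}\|Q\| .
$$
Since $\{H_2,\chi''\}=-Q''$, we can take $\chi=\chi'+\chi''$ and $Z_q=Q'-Q''$. ∎

### 4.2. Proof of Proposition 4.2

We argue by induction on $q=3,\dots,p$. Suppose that the Hamiltonian is $H_2+K$, where $K=O(u^3)$, the field $X_K$ is admissible, and the Taylor terms of $K$ of degree less than $q$ are in normal form. Initially $K=P$.

The term $Q$ of degree $q$ belongs to $\mathcal P_q$, and its norm is bounded by a power of $N$. Take $\chi$ and $Z_q$ from Lemma 4.3. The flow $\Phi^t$ of $X_\chi$ is symplectic and admissible, and $\Phi^t=\mathrm{Id}+O(u^{q-1})$. We have
$$
(H_2+K)\circ\Phi^1=H_2+K^+,\qquad K^+=K\circ\Phi^1+\int_0^1(Z_q-Q)\circ\Phi^t\,dt .
$$
The identity $X_{F\circ\Phi^t}=(d\Phi^{-t}[X_F])\circ\Phi^t$ shows that $X_{K^+}$ is admissible. Moreover, $K^+=K-Q+Z_q+O(u^{q+1})$. This completes the step.

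Let $\mathcal T$ be the composition of the time-one maps. Every exponent met in the construction depends only on $p$. ∎

## 5. Energy Estimates in Normal Form Coordinates

Fix $p$ and $\kappa$ as in Proposition 4.2. Let $k\ge6$ and $s=\nu+k$.

**Proposition 5.1 (Main energy estimate).** *There are $c,C>0$ such that the following holds for large $N$. If $u\in C^k([0,T];h^\nu)$ solves (2.3) and $N^\kappa|u|_0\le\delta\le c$ on $[0,T]$, then*
$$
[u(t)]_k\le C\exp\big(C(N^{-s/2}+\delta^{p-1})\,t\big)\,[u(0)]_k,\qquad0\le t\le T.
$$

### 5.1. The block energy

Following [18], we use a weight that is constant on each block below the threshold:
$$
\mathcal E(y)=\sum_jW_j^2|y_j|^2,\qquad W_j=\begin{cases}E_\alpha^s,&j\in B_\alpha,\ \alpha\le N,\\ \langle j\rangle^s,&\lambda_j>E_N.\end{cases}
$$
Then $\mathcal E(y)\sim\|y\|_s^2$, uniformly in $N$.

**Lemma 5.2.** *If $|D|<2$ and the multi-index is not selected, then*
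$$
\Big|\sum_i\sigma_iW_{j_i}^2\Big|\lesssim N^{-s/2}\langle j_1\rangle^s\langle j_2\rangle^s\langle j_3\rangle^{s/2}.\tag{5.1}
$$

*Proof.* Recall from (2.6) that $\langle j_1\rangle\sim\langle j_2\rangle$.

*Three high modes.* If $\lambda_{j_3}>N$, the trivial bound $O(\langle j_1\rangle^{2s})$ suffices.

*Only low modes.* If $\lambda_{j_3}\le N$ and $\lambda_{j_1}\le N^2$, the multi-index is balanced. Since $N^2<E_N$, the sum vanishes.

*Two high modes.* Suppose that $\lambda_{j_3}\le N$ and $\lambda_{j_1}>N^2$. The terms with $i\ge3$ are $O(N^{2s})$, hence $O(N^{-2s}\langle j_1\rangle^{2s})$. By (2.7), the first two terms give $\pm(W_{j_1}^2-W_{j_2}^2)$.

No cut $E_\alpha$ with $\alpha\le N$ separates $j_1$ from $j_2$. If these indices are below the threshold, they share a block and the difference is zero. If they are above it, (2.7) gives
$$
|W_{j_1}^2-W_{j_2}^2|\lesssim\langle j_3\rangle\langle j_1\rangle^{2s-1}\lesssim2^{-N}\langle j_3\rangle\langle j_1\rangle^{2s}.\qquad∎
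$$

**Lemma 5.3.** *Let $Z_q\in\mathcal P_q$ be in normal form.*

*(i) For $l=0,\dots,k$, the field $X_{Z_q}$ is a continuous polynomial map on $h^{\nu+l}$, of norm $\lesssim\|Z_q\|$.*

*(ii) For $y\in h^s$, one has $|\{\mathcal E,Z_q\}(y)|\lesssim N^{-s/2}\|Z_q\|\,\|y\|_s^q$.*

*Proof.* Group the indices into *cells*: two indices are in the same cell if they share a block and the value of $\langle j\rangle$. Denote this value by $\langle c\rangle$. At most two cells have a given value, and $W$ is constant on each cell.

Decompose each argument of $\widetilde Z_q$ according to cells and signs. By (2.6), the only contributions come from tuples with
$$
\Big|\sum_i\sigma_i\langle c_i\rangle\Big|\lesssim1.\tag{5.2}
$$
By (2.5), each contribution is at most
$$
C\|Z_q\|\,\langle c_1\rangle^{-\nu}\|U_{1,c_1}\|_0\prod_{i\ge2}\langle c_i\rangle^\nu\|U_{i,c_i}\|_0.\tag{5.3}
$$
Under (5.2), any $q-1$ cells determine the remaining one up to $O(1)$ choices. For nonnegative sequences, Cauchy–Schwarz therefore gives
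$$
\sum_{(5.2)}\prod_ia_i(c_i)\lesssim\|a_1\|_{\ell^2}\|a_2\|_{\ell^2}\prod_{i\ge3}\|a_i\|_{\ell^1}.\tag{5.4}
$$

(i) The case $l=0$ is the definition of $\mathcal P_q$. Let $l\ge1$, and regard $U_1\in h^{-\nu-l}\times h^{-\nu-l}$ as a test vector. By symmetry, assume that $\langle c_2\rangle$ is the largest of $\langle c_2\rangle,\dots,\langle c_q\rangle$. Then $\langle c_1\rangle\lesssim\langle c_2\rangle$, so the exponent $\nu$ of the ratio $\langle c_2\rangle/\langle c_1\rangle$ in (5.3) may be raised to $\nu+l$. Now apply (5.4) and the bound $\sum_c\langle c\rangle^\nu\|U_c\|_0\lesssim\|U\|_{\nu+1}$.

(ii) By (i) and density, we may take $y$ finitely supported. The bracket with $\mathcal E$ multiplies each contribution by $i\sum\sigma_iW_{c_i}^2$. A nonzero contribution contains a non-selected multi-index with $|D|<2$, so this factor obeys (5.1).

Order the cells decreasingly and use (5.3). Then apply (5.4) with
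$$
a_1(c)=a_2(c)=\langle c\rangle^s\|y_c\|_0,\qquad a_i(c)=\langle c\rangle^{\nu+s/2}\|y_c\|_0\quad(i\ge3).
$$
The last sequences have $\ell^1$ norm $\lesssim\|y\|_s$, because $s/2>\nu+1/2$. ∎

### 5.2. From time derivatives to Sobolev regularity

The remainder $X_{\mathcal R}$ need not take values in $h^s$. However, its time derivatives are small in $h^\nu$, and a correction of the unknown exchanges one kind of regularity for the other.

**Lemma 5.4.** *Let $v,F\in C^k(I;h^\nu)$ satisfy*
$$
\dot v=-i\Omega v+X_Z(v)+F,\tag{5.5}
$$
*with $|F|_0\le|v|_0$ and $N^\kappa|v|_0$ sufficiently small. Then there is another solution $(y,\widetilde F)$ of (5.5), with $y,\widetilde F\in C^0(I;h^s)$, such that at each time*
$$
\|\widetilde F\|_s\lesssim|F|_0,\qquad\|y\|_s\lesssim|v|_0,\qquad|v|_0\lesssim\|y\|_s+|F|_0 .
$$

*Proof.* Lemma 5.3(i) and the Leibniz rule give
$$
|X_Z(w)-X_Z(w')|_l\lesssim|w-w'|_l\qquad\text{if }|w|_l,|w'|_l\le N^{-\kappa}.\tag{5.6}
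$$
Starting from $(v_0,F_0)=(v,F)$, we construct solutions $(v_l,F_l)$ of (5.5) in $C^{k-l}(I;h^{\nu+l})$ with
$$
|v_l|_l\lesssim|v|_0,\qquad|F_l|_l\lesssim|F|_0 .
$$
Suppose that this has been done for some $l<k$. The identity $\Omega v_l=i(\dot v_l-X_Z(v_l)-F_l)$ shows that $v_l\in C^{k-l-1}(I;h^{\nu+l+1})$ and $|v_l|_{l+1}\lesssim|v|_0$. Set
$$
g=i\Omega^{-1}F_l,\qquad v_{l+1}=v_l+g,\qquad F_{l+1}=\dot g+X_Z(v_l)-X_Z(v_{l+1}).
$$
Since $-i\Omega g=F_l$, the new pair solves (5.5). We also have $|g|_{l+1}+|\dot g|_{l+1}\le2|F_l|_l$. Together with (5.6), this gives the required bounds at level $l+1$.

Conversely, the equation for $\dot v_l$ gives
$$
|v_l|_l\lesssim|v_l|_{l+1}+|F_l|_l\lesssim|v_{l+1}|_{l+1}+|F|_0 .
$$
The pair $(y,\widetilde F)=(v_k,F_k)$ has all the stated properties. ∎

*Proof of Proposition 5.1.* Put $v=\mathcal T^{-1}(u)$. For $C^1$ curves, (2.3) is equivalent to $\varpi(\dot u,\cdot)=dH(u)$ on $h^\nu$. Since $\mathcal T$ is symplectic, $v$ solves (5.5) with $F=X_{\mathcal R}(v)$. For $c$ small, (2.8) gives
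$$
|v|_0\sim|u|_0,\qquad|F|_0\lesssim\delta^{p-1}|v|_0 .
$$
Lemma 5.4 then provides $y$ and $\widetilde F$ with
$$
\|y\|_s\sim|u|_0,\qquad\|\widetilde F\|_s\lesssim\delta^{p-1}\|y\|_s .
$$
The curve $e^{it\Omega}y(t)$ is $C^1$ in $h^s$, and $\mathcal E$ is invariant under the linear flow. By Lemma 5.3(ii) and the bound $\|Z_q\|\,\|y\|_s^{q-2}\lesssim1$,
$$
\Big|\frac d{dt}\mathcal E(y)\Big|=\big|\{\mathcal E,Z\}(y)+d\mathcal E(y)[\widetilde F]\big|\lesssim(N^{-s/2}+\delta^{p-1})\,\mathcal E(y).
$$
Gronwall's lemma concludes the proof. ∎

### 5.3. Bootstrap and proof of Theorem 2.3

Given $r$, take $p=2r+1$, the corresponding $\kappa$, and $k_0=\lceil8\kappa r\rceil$. For $k\ge k_0$ and small $\varepsilon>0$, choose
$$
N=\lfloor\varepsilon^{-1/(4\kappa)}\rfloor,\qquad\delta=\varepsilon^{1/2}.
$$
Then $N^{-s/2}+\delta^{p-1}\lesssim\varepsilon^r$.

By Lemma 2.2, the local solution is $C^k$. As long as $[u(t)]_k\le\varepsilon^{3/4}$, we have $N^\kappa|u|_0\le\delta$. If in addition $t\le\varepsilon^{-r}$, Proposition 5.1 gives $[u(t)]_k\le C\varepsilon$. For small $\varepsilon$ this improves the assumed bound. By continuity, the solution and the estimate extend to $[0,\varepsilon^{-r}]$. Negative times are treated in the same way. ∎

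### 5.4. Proof of Theorems 1.1 and 1.2

**The Schrödinger equation.** The nonlinearity is smooth on the algebra $H^2_N=\{z\in H^2:\partial_nz=0\}$. By the proof of Lemma 2.2, a compatible datum generates a local solution in $C^k(I;H_N^2)$. It conserves the mass and continues while its $H^2$ norm stays bounded.

We use the reduction of [16]. Write
$$
z=e^{-i\theta}(a+w),\qquad\int w=0,\qquad a=a(w)=(\rho-\|w\|_{L^2}^2)^{1/2}.
$$
Near the ground state, $d_{s'}(z)\sim\|w\|_{H^{s'}}$ for $s'\ge2$. Put $g=f(|a+w|^2)(a+w)$. The mean of (1.1) gives $a\dot\theta=\operatorname{Re}\int g$, and therefore
$$
i\dot w=-\Delta w+G(w),\qquad G(w)=g-\int g-\frac wa\operatorname{Re}\int g.\tag{5.7}
$$
If $\mathsf F'=f$, then $G=\partial_{\bar w}\int\mathsf F(|a(w)+w|^2)$, so (5.7) is Hamiltonian. The map $G$ is smooth near $0$ on mean-zero functions in each $H^{s'}$, $s'\ge2$. It preserves the Neumann condition, and $G(w)=m(w+\bar w)+O(w^2)$.

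Let $\lambda_j$ be the nonzero Neumann eigenvalues of $-\Delta$. Weyl's law gives (2.1). Let $u$ be the sequence of coefficients, in a real orthonormal eigenbasis, of
$$
B\operatorname{Re}w+iB^{-1}\operatorname{Im}w,\qquad B=\big(1+2m(-\Delta)^{-1}\big)^{1/4}.
$$
This is a symplectic isomorphism from the mean-zero part of $H_N^2$ onto $h^1$. It turns (5.7) into (2.3), with frequencies (S), and (H) holds with $\nu=1$.

It remains to compare norms. Set
$$
A_l=\sum_{n\le k-l}\|\partial_t^nw\|_{H^{2l+2}},\qquad0\le l\le k .
$$
Differentiate (5.7) in time. Elliptic regularity for the Neumann problem gives $A_{l+1}\lesssim A_l$ when $A_l$ is small. Solving the same identities for the highest time derivative gives $A_l\lesssim A_{l+1}$ when $A_{l+1}$ is small. Thus
$$
[u]_k\sim A_0\sim A_k=\|w\|_{H^{2k+2}}
$$
as soon as either end is small. The same induction gives continuity in time with values in $H^{2k+2}$. Theorem 2.3 now yields Theorem 1.1.

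If $\partial M=\emptyset$, the argument applies with $H^{2\nu}$ in place of $H_N^2$, for any $\nu\in[1,2]$. This gives all large real exponents. ∎

**The plate equation.** Let $\lambda_j^2$ be the eigenvalues of the form $\|\Delta\psi\|_{L^2}^2$ on $H_0^2$. By min–max, $\lambda_j$ is at least the $j$-th Dirichlet eigenvalue of $-\Delta$, so (2.1) holds. With frequencies (P), set
$$
u=2^{-1/2}\big(\Omega^{1/2}\psi+i\Omega^{-1/2}\partial_t\psi\big).
$$
This identifies $H_0^2\times L^2$ with $h^{1/2}$. Equation (1.2) becomes (2.3), with
$$
P=-\int_M\int_0^{\psi(x)}f(x,\xi)\,d\xi\,dx,\qquad X_P=2^{-1/2}\,i\,\Omega^{-1/2}f(x,\psi).
$$
The map $\psi\mapsto f(x,\psi)$ is smooth from $H^2$ to $L^2$, so (H) holds with $\nu=1/2$.

Put $A_l=\sum_{n\le k+1-l}\|\partial_t^n\psi\|_{H^{2l}}$, so that $[u]_k\sim A_0+A_1$. If this is small, elliptic regularity for the clamped problem gives inductively $A_{l+2}\lesssim A_l+A_1$ for $0\le l\le k-1$. Conversely, if $(\psi,\partial_t\psi)$ is small in $H^{2k+2}\times H^{2k}$, the equation bounds $\partial_t^n\psi$ in $H^{2k+2-2n}$ for $n\le k+1$. Hence
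$$
[u]_k\sim\|\psi\|_{H^{2k+2}}+\|\partial_t\psi\|_{H^{2k}},
$$
and Theorem 2.3 yields Theorem 1.2. ∎

## Appendix A. Proof of Proposition 2.4

A counting function of order $E^{1+\delta}$ leaves room for many arithmetic progressions. We tune the amplitude of one mode so that its nonlinear frequency equals the step of one of them. Growth then follows from a positive commutator argument, in the spirit of [19].

**The system.** Take one mode $b$ with $\lambda=0$. For each $l\ge1$ and each $h\in2^{-l}\mathbb Z\cap[1,3]$, take a chain of modes $u_{l,h,n}$ with
$$
\lambda_{l,h,n}=hn,\qquad n\ge n_l:=\lceil2^{l/\delta}\rceil .
$$
Only $O(E^\delta)$ chains meet $[0,E]$, each in at most $E$ points. This gives the counting bound. Set
$$
P=\tfrac12|b|^4+2\operatorname{Re}\sum_{l,h,n}b\,u_{l,h,n}\,\bar u_{l,h,n+1}.
$$
Its vector field is a continuous polynomial on every $h^s$, $s\geq0$.

**The datum.** Given $m\in[1,4]$ and a large $l$, choose $h$ and $a>0$ such that
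$$
a^2=h-\sqrt m\in[2^{-l},2^{1-l}].
$$
We excite only $b$ and the chain $\psi_n=u_{l,h,n}$. Put $\mu=a^2n_l^{-2s}$, and take
$$
b(0)=a,\qquad\psi_{n_l}(0)=\sqrt{\mu/2},\qquad\psi_{n_l+1}(0)=-i\sqrt{\mu/2},
$$
with all other modes zero. Then $\varepsilon=\|u(0)\|_s\sim a$.

Write $J=\sum\psi_n\bar\psi_{n+1}$, $\omega_n=\sqrt{h^2n^2+m}$ and $\psi_{n_l-1}=0$. The equations are
$$
i\dot b=(\sqrt m+|b|^2)b+\bar J,\qquad i\dot\psi_n=\omega_n\psi_n+b\psi_{n-1}+\bar b\psi_{n+1}.
$$
They conserve $\sum|\psi_n|^2=\mu$. For $S=\sum n|\psi_n|^2$ and $Q=bJ$, they give
$$
\dot S=2\operatorname{Im}Q=-\frac d{dt}|b|^2 .
$$
Hence $|b|\le2a$, and the solution is global in $h^s$. Moreover, $|Q|\le2a\mu$ and $\big||b|^2-a^2\big|\le4a\mu t$.

**Growth.** A direct computation gives
$$
\dot J=i\sum_n(\omega_{n+1}-\omega_n)\psi_n\bar\psi_{n+1}+i\bar b\,|\psi_{n_l}|^2 .
$$
Since $\omega_{n+1}-\omega_n=h+O(n_l^{-2})$, it follows that
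$$
\dot Q=i(a^2-|b|^2)Q-i|J|^2+i|b|^2|\psi_{n_l}|^2+O(a\mu n_l^{-2}).
$$
Let $T=\Theta n_l/a$, with $\Theta$ fixed. The third term has nonnegative imaginary part. Since $\operatorname{Im}Q(0)=a\mu/2$, we obtain on $[0,T]$
$$
\frac{\operatorname{Im}Q}{a\mu}\ge\frac12-C\Big(\Theta^2a\,n_l^{2-2s}+\Theta n_l^{1-2s}+\frac{\Theta}{an_l}\Big)\ge\frac14
$$
for large $l$. Therefore $S(T)\ge\Theta n_l\mu/2$, and Jensen's inequality gives
$$
\|u(T)\|_s^2\ge\sum n^{2s}|\psi_n|^2\ge\mu\,(\Theta n_l/2)^{2s}=(\Theta/2)^{2s}a^2 .
$$
Choose $\Theta$ large in terms of $K$ and $s$, and let $l\to\infty$. Since $T\lesssim\Theta a^{-1-2/\delta}$, we eventually have $T\le\varepsilon^{-2-2/\delta}$. ∎
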